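\documentclass[11pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\setenumerate[1]{label=\textup{(\alph*)}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\renewcommand{\k}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathsf d}
\newcommand{\PP}{\mathsf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\tl}{\widetilde}
\newcommand{\defn}{\textbf}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
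\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[Counting matrix factorizations of cDV singularities]{Matrix factorizations of compound Du Val singularities\\ and Rogers--Ramanujan products of type ADE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_0(x,y,z)$ be a Kleinian singularity with Lie algebra $\g$ and Coxeter number $h$, and let $\gcd(n,h)=1$. We count the matrix factorizations of the threefold singularity $f_0+w^n$ over a finite field of characteristic greater than $h$, each with weight $|\Ext^1|^{1/2}/|\Aut|$. The total is an explicit infinite product of modulus $h+n$, the normalized character of a module over the minimal model $\mathcal W_\g(h,h+n)$. We also determine how the restriction to the surface $w=0$ is distributed.

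In type $A$ the product formula is equivalent to the Rogers--Ramanujan type identity for torus knot singularities conjectured by Huang--Jiang--Oblomkov and proved by Huang--Lau--Ono. Our theorem extends that identity to types $D$ and $E$, with one proof for all types.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\g$ be a simple Lie algebra of type ADE, with rank $r$, Coxeter number $h$ and exponents $m_1,\dots,m_r$. Fix a finite field $\k=\mathbb F_q$ of characteristic greater than $h$ and an integer $n\geq1$ with $\gcd(n,h)=1$. Put $t=q^{-1}$. This paper concerns the compound Du Val threefold singularity
\[ R=\k[\![x,y,z,w]\!]/(f_0+w^n), \]
where $f_0$ is the split Kleinian polynomial of type $\g$:
\[
\begin{array}{c|ccccc}
\g&A_r&D_r&E_6&E_7&E_8\\ \hline
f_0&xy+z^{r+1}&x^2+y^2z-z^{r-1}&x^2+y^3-z^4&x^2+y^3+yz^3&x^2+y^3+z^5
\end{array}
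\]
We count the maximal Cohen--Macaulay $R$-modules up to free summands, or equivalently the matrix factorizations of $f_0+w^n$ up to homotopy. Define the \defn{mass}
\begin{equation}\label{eq:mass}
\mass(R)=\sum_{[M]}\frac{|\Ext^1(M,M)|^{1/2}}{|\Aut M|}\in(0,\infty],
\end{equation}
where isomorphisms and automorphisms are taken in the homotopy category. By Lemma~\ref{lem:herbrand} below, this is the homotopy cardinality that Gorsky and Haiden \cite{GH} attach to an even-dimensional Calabi--Yau category. The sum is infinite for $n>1$, and its convergence is part of the problem.

For $\g=A_1$ and $n=3$ there is a single indecomposable object, and \eqref{eq:mass} is the Rogers--Ramanujan series $\sum_k t^{k^2}/(t;t)_k$. Our main result evaluates the mass in every case.

\begin{theorem}\label{thm:main}
Let $\gcd(n,h)=1$. Then
\[ \mass(R)=\prod_{i\geq1}(1-q^{-i})^{-\mathsf r(i)}, \]
where $\mathsf r(i)$ is the number of pairs $(j,l)$ with $1\leq j\leq r$, $1\leq l<n$ and $m_j+l\equiv hi\pmod{h+n}$.
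\end{theorem}

The right-hand side is the normalized character of the irreducible module of least conformal weight over $\mathcal W_\g(h,h+n)$; see the end of \S\ref{sub:product}. The sum of $\mathsf r$ over a period is the Milnor number $r(n-1)$.

\begin{example}
For $x^2+y^3-z^4+w^5$ the modulus is $17$, and $\mathsf r(\pm1),\dots,\mathsf r(\pm8)$ are $2,2,1,1,3,1,0,2$.
\end{example}

The theorem has a refinement. The restriction of $M$ to $w=0$ is a sum $\bigoplus_iM_i^{\oplus\lambda_i}$ of the $r$ indecomposable matrix factorizations of $f_0$, so it determines a dominant weight $\lambda=\sum\lambda_i\omega_i$. Let $\mass_\lambda(R)$ be the corresponding part of \eqref{eq:mass}. Below, $Q$ is the root lattice, $p_\lambda$ is the $q$-Whittaker polynomial, and $\sgn$ is the sign function of \S\ref{sub:roots}. We put
\[ \Delta(g)=\frac{n|g|^2/2-(\rho,g)}{h}. \]

\begin{theorem}\label{thm:refined}
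For every dominant weight $\lambda$,
\[ \mass_\lambda(R)=\frac{t^{|\lambda|^2/2}}{\prod_i(t;t)_{\lambda_i}}\sum_{g\in Q}\sgn(\rho-ng)\,t^{\Delta(g)}\,[e^g]p_\lambda. \]
\end{theorem}

Our starting point is the work of Huang, Jiang and Oblomkov \cite{HJO}. They expressed the groupoid volume of finite $\k[\![T^a,T^b]\!]$-modules through a series $N_{a,b;\infty}$, and conjectured that $N_{a,b;\infty}(t,1)$ is a character of the type $A$ minimal model $\mathcal W_a(a,a+b)$. Lau and Ono \cite{LO} proved the case $a=3$. Huang, Lau and Ono \cite{HLO} proved the conjecture using the rational shuffle theorem and cylindric partitions, and Oblomkov \cite{Obl} extended the product formula to all plane branches. The link with \eqref{eq:mass} is Kn\"orrer periodicity.

\begin{proposition}\label{prop:typeA}
If $\g=A_{a-1}$ and $n=b$, then $\mass(R)=N_{a,b;\infty}(t,1)$.
\end{proposition}

So in type $A$, Theorem~\ref{thm:main} gives a different proof of the identity of \cite{HLO}. In types $D$ and $E$ with $n\geq3$, the singularity has corank three and is not a suspension of a plane curve. There is then no curve normalization or gap poset to count with. We work instead with the Kleinian section $w=0$, whose root system is the one that appears in the character.

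\section{Definitions and notation}
We write $(a;t)_k=\prod_{j=0}^{k-1}(1-at^j)$, and $\qb{k}{l}$ for the Gaussian binomial coefficient in $q$.

\subsection{Root systems}\label{sub:roots}
Let $I$ be the set of vertices of the Dynkin diagram, with adjacency $i\sim j$. Let $Q\subseteq P$ be the root and weight lattices, $W$ the Weyl group and $\rho$ the Weyl vector. Roots have $|\alpha|^2=2$. We write $\zeta^s=\exp(2\pi\sqrt{-1}\,s/h)$.

For $u\in P$, put $\sgn(u)=\det\sigma$ if $u\in\sigma\rho+hQ$ with $\sigma\in W$, and $\sgn(u)=0$ if there is no such $\sigma$. The only weight in the interior of the $h$-fold dilated fundamental alcove is $\rho$. Hence
\begin{equation}\label{eq:anti}
\text{every $W$-anti-invariant function on $P/hQ$ is a multiple of }\sgn.
\end{equation}
This applies to $u\mapsto\sgn(ku+h\beta)$ for $k\in\Z$ and $\beta\in P$. It also applies to $u\mapsto\sum_\sigma\det(\sigma)\zeta^{(\sigma\rho,u)}$, so $\sgn$ is a linear combination of the characters $\zeta^{(\sigma\rho,\cdot)}$. Macdonald's identity \cite{Mac} reads
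\begin{equation}\label{eq:mac}
\sum_{u\in P}\sgn(u)\,t^{(|u|^2-|\rho|^2)/2h}e^{u-\rho}=(t;t)_\infty^r\prod_{\alpha>0}(e^{-\alpha};t)_\infty(te^\alpha;t)_\infty.
\end{equation}

Let $p_\lambda$ be the symmetric Macdonald polynomial with parameters $(t,0)$. The $p_\lambda$ form a basis of the $W$-invariants. For $\lambda\neq0$, the product of $p_\lambda$ with \eqref{eq:mac} has zero constant term. We also use the expansion \cite{CF}
\begin{equation}\label{eq:theta}
\sum_\lambda\frac{t^{|\lambda|^2/2}}{\prod_i(t;t)_{\lambda_i}}\,p_\lambda=\frac1{(t;t)_\infty^r}\sum_{g\in P}t^{|g|^2/2}e^g.
\end{equation}

\subsection{The preprojective algebra}
Let $\Pi$ be the preprojective algebra of the Dynkin diagram, with arrows in degree $1/2$. It is self-injective, with degrees in $[0,h/2-1]$. Let $\Pi_\lambda$ be the projective module containing $\lambda_i$ copies of the $i$-th indecomposable projective. We quote two facts.

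First, for $\Pi$-modules $V,V'$ there is a complex \cite[proof of Lemma~1]{CB}
\begin{equation}\label{eq:CB}
\bigoplus_i\Hom(V_i,V'_i)\to\bigoplus_{(i,j):\,i\sim j}\Hom(V_i,V'_j)\to\bigoplus_i\Hom(V_i,V'_i)
\end{equation}
with cohomology $\Hom_\Pi(V,V')$, $\Ext^1_\Pi(V,V')$ and $\Hom_\Pi(V',V)^*$. For graded modules, its maps preserve degree once the degrees in the three terms are lowered by $0$, $1/2$ and $1$.

Second, let $g=\lambda-\sum v_i\alpha_i$. The complex variety of submodules of $\Pi_\lambda$ with codimension vector $(v_i)$ is Nakajima's Lagrangian quiver variety \cite{ST}. Its homology is spanned by algebraic cycles \cite{Nak01}, and its Betti numbers satisfy
\begin{equation}\label{eq:betti}
\sum_kb_{2k}\,t^{(|\lambda|^2-|g|^2)/2-k}=[e^g]p_\lambda.
\end{equation}
Indeed, both sides are graded weight multiplicities of the local Weyl module, by \cite{KN} and by \cite{FL,Ion} respectively.

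\subsection{Matrix factorizations of $f_0$}
Put $S=\k[x,y,z]$ and $F=\k(\!(w)\!)$. Grade $S$ so that $f_0$ has degree $h$, with $\deg x=\deg y$ in type $A$. A \defn{matrix factorization} of $f$ is a finite free $\Z/2$-graded module with an odd endomorphism $\dd$ such that $\dd^2=f$. We write $C^i(M,N)$ for the linear maps of parity $i$, with differential $[\dd,-]$ and cohomology $H^i(M,N)$. In a graded factorization of $f_0$, the map $\dd$ has degree $h/2$. We then lower all degrees in $C^i$ by $ih/2$, so that the differential preserves degree.

By the algebraic McKay correspondence \cite{Aus,AIR}, the homotopy category of matrix factorizations of $f_0$ is Krull--Schmidt, with indecomposable objects $M_i$ for $i\in I$. It is the same over $S$ and over its completion. The $M_i$ can be graded so that $\bigoplus_{i,j}H^0(M_i,M_j)\cong\Pi$ as graded algebras. The signs in our table ensure that every $M_i$ is defined over $\k$.

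For $c\in F$ and a factorization of $f_0+c$ over $S\otimes F$, define the Kapustin--Li trace
\[ \tr(a)=\operatorname{Res}\left[\frac{\operatorname{str}(\partial_x\dd\,\partial_y\dd\,\partial_z\dd\;a)}{\partial_xf_0,\ \partial_yf_0,\ \partial_zf_0}\right]. \]
It vanishes on boundaries, because $[\dd,\partial_x\dd]=\partial_xf_0$, and likewise for $y$ and $z$. The next lemma is known \cite{DM}; we recall why it holds in our characteristic.

\begin{lemma}\label{lem:duality}
For a graded factorization $M$ of $f_0$, the form $\tr(ab)$ pairs the degree $\epsilon$ part of $H^0(M,M)$ perfectly with the degree $-1-\epsilon$ part of $H^1(M,M)$, in either order.
\end{lemma}
\begin{proof}
The complex $C=C(M,M)$ becomes contractible after inverting $\partial_zf_0$. So $a\mapsto\partial_z\dd\,a/\partial_zf_0$ induces an isomorphism from $H(C)$ to $H(C\otimes(S[1/\partial_zf_0]/S))$, inverse to the connecting map. Repeating this with $y$ and $x$ identifies $H(C)$ with the cohomology of $C\otimes H^3_{(x,y,z)}(S)$. The supertrace and the residue identify this last complex with the graded dual of $C$. The degree $-1$ comes from $\deg(xyz)=h+1$.
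\end{proof}

In particular $H^1(M_i,M_j)$ has degrees in $[-h/2,-1]$, and these degrees are integers if $i=j$.

\section{Main ingredients}\label{sec:ingredients}
We regard a factorization of $f_0+w^n$ as a deformation of a factorization of $f_0$, and we vary the filtration that measures the size of the deformation.

Let $f=f_0+c$ with $c\in\{0,w^n\}$. A \defn{slope} is a real number $\nu\geq0$, with $\nu<n/h$ if $c=w^n$. For homogeneous $s\in S$, give $sw^j$ the \defn{order} $\nu\deg s+j$. Let $S_\nu$ be the completion of $S[w^{\pm1}]$ with respect to order. A \defn{$\nu$-factorization} is a matrix factorization of $f$ over $S_\nu$, with a real order assigned to each basis vector, such that $\dd$ raises orders by at least $\nu h/2$. We lower orders in $C^i$ by $i\nu h/2$, so that $C_{\geq s}$ and $C_{>s}$ are subcomplexes.

The order zero part of $\dd\in C^1$ is a graded factorization of $f_0$ over $S[w^{\pm1}]$, called the \defn{reduction}. Let $\cC_\nu$ be the homotopy category of these graded factorizations. We write $\bar H^i(N,N')$ for their cohomology modules, which are graded over $\k[w^{\pm1}]$. Morphisms in $\cC_\nu$ are the elements of $\bar H^0$ of order zero. For a graded $\k[w^{\pm1}]$-module $T$, put
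\[ \|T\|=\sum_{-\nu\leq s\leq0}\dim_\k T_s. \]

Let $M_i(\xi)$ be $M_i\otimes\k[w^{\pm1}]$, where a basis vector of degree $\epsilon$ has order $\nu\epsilon+\xi$. A \defn{configuration} is a sum $M=\bigoplus_{k=1}^LM_{i_k}(\xi_k)$, and its \defn{type} is $\sum\omega_{i_k}$. It is \defn{generic} if $\xi_k-\xi_l\notin\Z+\frac\nu2\Z$ for $k\neq l$.

Every $N\in\cC_\nu$ is isomorphic to a configuration. To see this, split an isomorphism $N|_{w=1}\cong\bigoplus M_{i_k}$ and its inverse into $\R/\Z$-homogeneous parts. This makes $N$ a retract of a configuration, whose summands have local endomorphism rings. Thus $N\mapsto\PP_N=\bigoplus_j\bar H^0(M_j,N)$ is an equivalence from $\cC_\nu$ to the finitely generated graded projective $\Pi[w^{\pm1}]$-modules.

\begin{definition}
A \defn{lift} of $N\in\cC_\nu$ is a $\nu$-factorization $\tl N$ together with an isomorphism in $\cC_\nu$ from $N$ to its reduction. Two lifts are \defn{equivalent} if there is a cycle of order $\geq0$ between them that induces the identity of $N$.

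For a lift $\tl N$, write $C=C(\tl N,\tl N)$. Let $O(\tl N)$ be the quotient of $\bar H^0(N,N)$ by the leading terms of cycles of $C$, and let $\tor(\tl N)=\dim_\k\ker(H^1(C_{>0})\to H^1(C))$. Define
\[ \den(\tl N)=t^{(\tor(\tl N)+\|O(\tl N)\|)/2}. \]
For $c=w^n$, let $\Vol(N)$ be the sum of $\den(\tl N)$ over the equivalence classes of lifts. For $c=0$, say that $\tl N$ has \defn{generic type} $\mu$ if $\bigoplus_jH^0(M_j,\tl N)\cong\Pi_\mu\otimes F$. Let $\Vol_\mu(N)$ be the same sum over the lifts of generic type $\mu$.
\end{definition}

A cycle of order $\geq0$ with invertible reduction is a homotopy equivalence through maps of order $\geq0$. Indeed, if $\eta$ contracts the reduction of its cone, then $[\dd,\eta]\in1+C^0_{>0}$ is invertible. So equivalence of lifts is symmetric, and it preserves $\den$.

The $\Vol_\mu$ play the role of nilpotent orbital integrals. To state their values, let $\mathcal L$ be the group of finitely supported functions $I\times\R/\Z\to\Z$. For $m,v\in\mathcal L$, put $\lambda(m)=\sum_{i,s}m_i(s)\omega_i$ and
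\begin{gather*}
(Cv)_i(s)=v_i(s)+v_i(s-\nu)-\sum_{j\sim i}v_j(s-\nu/2),\\
[v,m]=\sum_i\sum_{s\in[0,1)}\ \sum_{s\leq\xi\leq s+\nu}v_i(s)m_i(\xi),\qquad \kappa(m,v)=[v,m]-\tfrac12[v,Cv].
\end{gather*}
The form $[v,Cv']$ is symmetric and even. So $\kappa$ is an integer, and
\begin{equation}\label{eq:add}
\kappa(m,v+v')=\kappa(m,v)+\kappa(m-Cv,v').
\end{equation}
A configuration has a multiplicity function $m\in\mathcal L$. A graded $\Pi[w^{\pm1}]$-module has a dimension vector $v\in\mathcal L$.

\begin{theorem}\label{thm:nilpotent}
Let $N$ be a configuration with multiplicity function $m$, and let $\mu$ be dominant. Then
\[ \Vol_\mu(N)=\sum_Ut^{\kappa(m,v)},\qquad v=\dim\PP_N/U, \]
where $U$ runs over the graded submodules of $\PP_N$ with $\lambda(m-Cv)=\mu$. Moreover, every lift with $c=0$ has some generic type $\mu$, and then $\rk O(\tl N)=|\lambda(m)|^2-|\mu|^2$.
\end{theorem}

\begin{theorem}\label{thm:expansion}
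Let $c=w^n$. There are unique numbers $\Gamma_\mu$, independent of $\nu$ and $N$, such that
\[ \Vol(N)=\sum_\mu\Gamma_\mu\Vol_\mu(N)\qquad\text{for all }0\leq\nu<n/h\text{ and }N\in\cC_\nu. \]
We have $\Gamma_0=1$, and $\sum_\mu\Gamma_\mu\Vol_\mu(M)=0$ for every nonzero generic configuration $M$ at $\nu=n/h$. Every lift of an object of type $\lambda$ has $\rk O=|\lambda|^2$.
\end{theorem}

\begin{theorem}\label{thm:germs}
We have $\Gamma_\mu=\sum_{g\in W\mu\cap Q}\sgn(\rho-ng)\,t^{\Delta(g)}$.
\end{theorem}

Theorem~\ref{thm:expansion} is a Shalika germ expansion. Its proof by varying a filtration is modelled on the homogeneity arguments of Waldspurger and DeBacker \cite{Wal,DeB}. Germ expansions were applied to plane curves in \cite{KT,Obl}. The sums in Theorem~\ref{thm:nilpotent} are specializations of Nakajima's $t$-analogues of $q$-characters \cite{Nak04}. Links between these and triangulated categories go back to \cite{HL,KS}.

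For Theorem~\ref{thm:germs} we view $\Gamma$ as a linear functional on $W$-invariants. Central elements at the slope $n/h$ show that, up to a Gaussian factor, it is a combination of $h^r$ point evaluations. An expansion at $t=1$ leaves only $|W|$ of these points. Finally, each $\Gamma_\mu$ involves only integer powers of $t$, and this determines the coefficients.

\section{A finite-dimensional model and wall-crossing}
Fix $M=\bigoplus_{k=1}^LM_{i_k}$ over $S$, with differential $\dd_0$. Write $C=C(M,M)$, $\partial=[\dd_0,-]$, $H=H(M,M)$ and $H_F=H\otimes F$. A parameter $p=(\nu,\xi_1,\dots,\xi_L)$ turns $M$ into a configuration $M(p)$, and defines lattices $H^i_{>s}$ and $H^i_{\geq s}$ in $H^i_F$. We say that $p$ lies on a \defn{wall} if $H^1_{\geq0}\neq H^1_{>0}$. All degrees in $H^1$ are negative, so the walls form a locally finite set of hyperplanes transverse to the $\nu$-direction.

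\subsection{The model}
Choose degree-preserving maps $\iota:H\to C$, $\pi:C\to H$ and $\eta:C^i\to C^{i-1}$ that respect the blocks of $M$ and satisfy
\[ \pi\iota=1,\qquad 1-\iota\pi=\partial\eta+\eta\partial,\qquad \eta^2=0,\quad\eta\iota=0,\quad\pi\eta=0,\qquad\iota(1)=1. \]
For $\gamma\in H^1_F$, the equation $\delta=\iota\gamma-\eta(\delta^2)$ has a unique solution $\delta_\gamma\in C^1\otimes F$ whose terms have negative degree. Call $\gamma$ a \defn{point} if $(\dd_0+\delta_\gamma)^2=f$, and write $M_\gamma$ for this factorization.

For points $\gamma,\gamma'$, the differential of $C(M_\gamma,M_{\gamma'})$ differs from $\partial$ by terms that lower the degree. The homological perturbation lemma gives a differential $D_{\gamma,\gamma'}$ on $H_F$ and a contraction $(\iota',\pi',\eta')$ onto it, all defined by finite sums. Since $\eta(1)=0$ and $\eta(\delta_\gamma)=0$, the perturbation formulas give
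\begin{equation}\label{eq:one}
\iota'(1)=1,\qquad\pi'(1)=1,\qquad D_{\gamma,\gamma'}(1)=\gamma'-\gamma.
\end{equation}

None of this depends on $p$. If $\gamma,\gamma'\in H^1_{\geq0}$, then none of these maps lowers order, so they extend to the completions over $S_\nu$. In that case the order zero part $\bar\gamma$ of $\gamma$ is a point for $c=0$, and $M_\gamma$ is a lift of $M_{\bar\gamma}\in\cC_\nu$.

\begin{lemma}\label{lem:model}
Let $\bar\gamma$ be a point for $c=0$ that is homogeneous of order zero. Every lift of $M_{\bar\gamma}$ is equivalent to $M_\gamma$ for some point $\gamma\in\bar\gamma+H^1_{>0}$. Two such points give equivalent lifts if and only if $D_{\gamma,\gamma'}(1+b)=0$ for some $b\in H^0_{>0}$.
\end{lemma}
\begin{proof}
Let $\tl N$ be a lift with reduction $\bar N$, and represent the given isomorphism by a cycle $\bar a:M_{\bar\gamma}\to\bar N$. We seek $\dd$ and $a$, with reductions $\dd_0+\delta_{\bar\gamma}$ and $\bar a$, such that $\dd^2-f$ and $\dd_{\tl N}a-a\dd$ vanish. Suppose both errors have order $\geq s>0$. Their order $s$ parts form a cycle in the cone of the quasi-isomorphism $C(M_{\bar\gamma},M_{\bar\gamma})\to C(M_{\bar\gamma},\bar N)$, so corrections of order $s$ remove them. The orders that occur lie in a discrete monoid, so the process converges.

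Next we conjugate to achieve $\eta(\dd-\dd_0)=0$. Conjugation by $1+b$, with $b\in\im\eta$ of order $s>0$, changes the order $s$ part of $\eta(\dd-\dd_0)$ by $-b-\eta[\delta_{\bar\gamma},b]$. The operator $\eta[\delta_{\bar\gamma},-]$ lowers degree, so it is locally nilpotent on each graded piece, and we can again proceed order by order. Now $\delta=\dd-\dd_0$ satisfies $\delta=\iota\gamma-\eta(\delta^2)$ with $\gamma=\pi\delta$. The leading term of $\delta-\delta_\gamma$ is killed by $1+\eta[\delta_{\bar\gamma},-]$, so $\delta=\delta_\gamma$.

An equivalence can be changed by a boundary so that its reduction is exactly $1$. The last assertion then follows from \eqref{eq:one} by applying $\pi'$ and $\iota'$.
\end{proof}

\subsection{The density as a volume}
For a point $\gamma$, write $D=D_{\gamma,\gamma}$ and $B_\gamma=D(H^0_F)$. Put $\langle a,b\rangle_\gamma=\tr(\iota'a\cdot\iota'b)$, using the trace of $M_\gamma$. Then $\langle Da,b\rangle_\gamma=\pm\langle a,Db\rangle_\gamma$. The perturbation lowers degree, so $\langle a,b\rangle_\gamma=\langle a,Jb\rangle_0$ for a unipotent operator $J$, and the pairing is perfect. Therefore
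\[ \Omega(Da,Db)=\langle a,Db\rangle_\gamma \]
is a nondegenerate bilinear form on $B_\gamma$.

For a lattice $\Lambda\subset B_\gamma$, let $\Lambda^\vee=\{b:\Omega(\Lambda,b)\subseteq w\k[\![w]\!]\}$. Let $\vol_\gamma$ be the Haar measure with $\vol_\gamma(\Lambda)\vol_\gamma(\Lambda^\vee)=1$. It does not depend on $p$. For a homogeneous point $\bar\gamma$, we regard $B_{\bar\gamma}$ as a graded $\k[w^{\pm1}]$-module.

\begin{lemma}\label{lem:volume}
For a point $\gamma\in H^1_{\geq0}$,
\[ \vol_\gamma(DH^0_{>0})=t^{\|B_{\bar\gamma}\|/2}\den(M_\gamma),\qquad \dim_FB_\gamma=\rk B_{\bar\gamma}+\rk O(M_\gamma). \]
\end{lemma}
\begin{proof}
The operator $J$ preserves the order filtration. By Lemma~\ref{lem:duality}, the lattice dual to $H^0_{\geq-\nu}$ is $H^1_{>0}$, so $(DH^0_{\geq-\nu})^\vee=B_\gamma\cap H^1_{>0}$. The index of $DH^0_{>0}$ in $B_\gamma\cap H^1_{>0}$ is $q^{\tor(M_\gamma)}$.

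The quotient of $H^0[w^{\pm1}]$ by the leading terms of $\ker D$ is an extension of $B_{\bar\gamma}$ by $O(M_\gamma)$. This proves the second formula. It also shows that the index of $DH^0_{>0}$ in $DH^0_{\geq-\nu}$ is $q^{\|B_{\bar\gamma}\|+\|O(M_\gamma)\|}$. The product of the two indices is $\vol_\gamma(DH^0_{>0})^{-2}$.
\end{proof}

\begin{proposition}\label{prop:wall}
Let $\mathsf V$ be $\Vol$ or $\Vol_\mu$, and let $p'$ be sufficiently close to $p=(\nu,\xi)$.
\begin{enumerate}
\item If $H^1_{>0}$ is the same at $p$ and $p'$, then $\mathsf V(M(p'))=\mathsf V(M(p))$. This applies if $p$ lies on no wall, or if $p'=(\nu+\varepsilon,\xi)$ with $\varepsilon>0$.
\item If $p'=(\nu-\varepsilon,\xi)$ with $\varepsilon>0$, then
\[ \mathsf V(M(p'))=\sum_{\bar\gamma}t^{\|B_{\bar\gamma}\|/2}\,\mathsf V(M_{\bar\gamma}). \]
Here the right-hand side is computed at $p$, and $\bar\gamma$ runs over the finitely many homogeneous points of order zero for $c=0$.
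\end{enumerate}
\end{proposition}
\begin{proof}
For $i=0,1$ we have $H^i_{>0}(p)\subseteq H^i_{>0}(p')\subseteq H^i_{\geq0}(p)$. The generic type of a point does not depend on the parameter.

(a) The same points represent the lifts at $p$ and at $p'$. The image $\mathfrak n$ of $H^0_{>0}(p')$ in $\End M(p)$ is a nilpotent subalgebra. The group $1+\mathfrak n$ acts on the classes of lifts at $p$ by changing the isomorphism with the reduction, and it preserves $\den$. By Lemma~\ref{lem:model}, its orbits are the classes at $p'$. The stabilizer of $M_\gamma$ is $1+\mathfrak n_\gamma$, where $\mathfrak n_\gamma$ is the image of $\ker D\cap H^0_{>0}(p')$. So the orbit has size
\[ |\mathfrak n/\mathfrak n_\gamma|=[DH^0_{>0}(p'):DH^0_{>0}(p)]. \]
Now apply Lemma~\ref{lem:volume} at both parameters.

(b) Degrees are nonnegative in $H^0$ and negative in $H^1$. Hence $H^0_{>0}(p')=H^0_{>0}(p)$ and $H^1_{>0}(p')=H^1_{\geq0}(p)$. By \eqref{eq:one}, points that are equivalent at $p'$ have the same reduction $\bar\gamma$ at $p$. So the classes of lifts of $M(p')$ are the classes of lifts of the various $M_{\bar\gamma}$, and Lemma~\ref{lem:volume} compares their densities.
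\end{proof}

\section{Nilpotent volumes and proof of Theorems~\ref{thm:nilpotent} and \ref{thm:expansion}}
\subsection{Proof of Theorem~\ref{thm:nilpotent}}
Here $c=0$, so every object of $\cC_\nu$ is a lift of itself. For a lift $\tl N$, let $U(\tl N)\subseteq\PP_N$ consist of the leading terms of cycles $M_j\to\tl N$. We fix a graded submodule $U$, put $V=\PP_N/U$ and $v=\dim V$, and sum over the lifts with $U(\tl N)=U$.

Applying \eqref{eq:CB} to $V$ and a simple module, and using $0\to U\to\PP_N\to V\to0$, gives
\begin{equation}\label{eq:topsoc}
\dim(\operatorname{top}U)_j(s)-\dim(\operatorname{soc}V)_j(s-\nu)=(m-Cv)_j(s).
\end{equation}
Choose a triangle $X\to N\to Y\xrightarrow{\phi}X[1]$ of configurations such that $\PP_X\to U$ is a projective cover. Then $V\to\PP_Y$ is an injective hull. By Lemma~\ref{lem:duality}, $\PP_{M_j[1]}$ has its socle at $j$. So \eqref{eq:topsoc} says that the types of $X$ and $Y[-1]$ differ by $\mu=\lambda(m-Cv)$.

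We use the model for $M=X\oplus Y$ and replace $N$ by $M_\phi$. Every $\gamma\in H^1(Y,X)_F$ is a point, with $\delta_\gamma=\iota\gamma$. Call $\gamma$ \emph{injective} if it is injective on $H^0(M_j,Y)_F$ for all $j$. It is then split injective, since $\Pi$ is self-injective. Put $\mathfrak d=H^0(X,X)_F\oplus H^0(Y,Y)_F$.

\smallskip\noindent\emph{Step 1. The classes of lifts with $U(\tl N)=U$ correspond to the orbits of $1+\mathfrak d_{>0}$ on the injective elements of $\phi+H^1(Y,X)_{>0}$.}

Let $\tl N$ be such a lift, with reduction exactly $M_\phi$. Lift the inclusion of $X$ to a cycle $a:X\to\tl N$. By successive approximation, $a$ is surjective on $H^0(C_{>s}(M_j,-))$ for all $j$ and $s$. Let $\tl Y$ be its cone. Then we have injections
\[ H^0(C_{>s}(M_j,\tl Y))\hookrightarrow H^1(C_{>s}(M_j,X))\hookrightarrow H^1(C_{\geq s}(M_j,X)). \]
So the first group injects into $H^0(C_{\geq s}(M_j,\tl Y))$. By the long exact sequence, every homogeneous map from $M_j[1]$ to the reduction of $\tl Y$ lifts to a cycle. The $M_j[1]$ exhaust the indecomposables up to grading, so the canonical map $Y\to\operatorname{Cone}(X\to M_\phi)$ lifts. Together with $a$, this lift puts $\tl N$ in triangular form. It gives an equivalence $M_\gamma\to\tl N$ with $\gamma\in\phi+H^1(Y,X)_{>0}$, and $\gamma$ is injective by the display above. Conversely, if $\gamma$ is injective, the long exact sequence shows that $U(M_\gamma)=U$.

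Points in one orbit give equivalent lifts, by a triangular map. Conversely, let $b:M_\gamma\to M_{\gamma'}$ be a cycle with reduction $1$, and let $a,a'$ be the inclusions of $X$. The cycle $ba-a'$ has positive order, so it factors through $a'$ up to a homotopy, with both the factor and the homotopy of positive order. After changing $b$ by a boundary, we may therefore assume that $b$ is triangular. Its diagonal part gives an element of $1+\mathfrak d_{>0}$ that carries $\gamma$ to $\gamma'$. This proves Step 1.

For injective $\gamma$, the generic type of $M_\gamma$ is $\mu$. Injective elements exist only if $\mu$ is dominant, and then their complement has measure zero. Assume from now on that $\mu$ is dominant.

\smallskip\noindent\emph{Step 2. The sum of the densities of these lifts is $t^{\|\bar H^0(X,Y)\|-\|B_\phi\|/2}$.}

The differential $D$ is strictly triangular for the blocks of $X\oplus Y$. It kills $H^0(Y,X)_F$, and its first-order components are given by composition with $\gamma$:
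\[ D_1:\mathfrak d\to H^1(Y,X)_F,\qquad D_2:H^0(X,Y)_F\to H^1(X,X)_F\oplus H^1(Y,Y)_F. \]
For injective $\gamma$, the map $D_1$ is surjective and $D_2$ is injective. Hence
\[ B_\gamma=H^1(Y,X)_F\oplus DH^0(X,Y)_F\cong H^1(Y,X)_F\oplus H^0(X,Y)_F. \]
Strictly triangular matrices have zero supertrace. So the first summand is isotropic for $\Omega$, and the two summands are paired by $\pm\langle\,,\rangle_0$ in either order. Thus $\vol_\gamma$ is a product measure that does not depend on $\gamma$. We normalize its factors so that $H^1(Y,X)_{>0}$ and $H^0(X,Y)_{\geq-\nu}$ have volume one. Then
\[ \vol_\gamma(DH^0_{>0})=\vol(D_1\mathfrak d_{>0})\;t^{\|\bar H^0(X,Y)\|}. \]

Modulo a high power of $w$, the stabilizer of $\gamma$ in $1+\mathfrak d_{>0}$ is $\{1+b:D_1b\equiv0\}$. So the orbit of $\gamma$ has the same volume as $D_1\mathfrak d_{>0}$. The volumes of the orbits add up to one, and Lemma~\ref{lem:volume} completes Step 2.

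\smallskip\noindent\emph{Step 3. The exponent.}

Now take $D,D_1,D_2$ at the homogeneous point $\phi$. As graded $\k[w^{\pm1}]$-modules, $B_\phi/\im D_1\cong\bar H^0(X,Y)/Z$, where $Z$ is the image of $\bar H^0(N,N)$. Therefore
\[ T:=\bar H^0(X,Y)+\bar H^1(Y,X)-B_\phi=Z+\operatorname{coker}D_1 \]
in the Grothendieck group of such modules. Duality replaces the order $s$ by $-\nu-s$, so it preserves $\|\cdot\|$. The exponent in Step 2 is thus $\|T\|/2$.

The module $\operatorname{coker}D_1$ is dual to $\ker D_2=\Hom(U,V)$. The module $Z$ is the image of $\Hom(\PP_N,V)$ in $\Hom(U,V)$. The exact sequence
\[ 0\to\End V\to\Hom(\PP_N,V)\to\Hom(U,V)\to\Ext^1(V,V)\to0 \]
and the complex \eqref{eq:CB} now give
\[ \|T\|=2\|\Hom(\PP_N,V)\|-\bigl(2\|\End V\|-\|\Ext^1(V,V)\|\bigr)=2[v,m]-[v,Cv]=2\kappa(m,v). \]
The same computation with ranks gives $\rk O(M_\gamma)=\dim B_\gamma-\rk B_\phi=\rk T=|\lambda(m)|^2-|\mu|^2$.\qed

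\subsection{Proof of Theorem~\ref{thm:expansion}}
Let $M$ have type $\lambda$, and consider a term $\bar\gamma$ in Proposition~\ref{prop:wall}(b). It is itself a lift of $M(p')$ for $c=0$, and its generic type is the type $\lambda'$ of $M_{\bar\gamma}$. By Theorem~\ref{thm:nilpotent},
\begin{equation}\label{eq:drop}
\lambda'\leq\lambda\text{ in the dominance order},\qquad\rk B_{\bar\gamma}=|\lambda|^2-|\lambda'|^2.
\end{equation}
If $\lambda'=\lambda$, then $U$ is all of $\PP_{M(p')}$, so $\bar\gamma$ is equivalent to $0$ at $p'$. By \eqref{eq:one} this forces $\bar\gamma=0$. Hence the jump of $\mathsf V(M(p))$ across a wall is a combination of values of $\mathsf V$ on smaller types. Its coefficients are the same for $\Vol$ and for every $\Vol_\mu$.

Next let $M\neq0$, let $\nu=n/h$, and let $\xi$ be generic. This parameter lies on no wall. The off-diagonal blocks are excluded by genericity. The diagonal blocks of $H^1$ have integer degrees $-j$ with $1\leq j\leq h/2$, and $nj/h\notin\Z$ because $\gcd(n,h)=1$. A point that has positive order at a slightly smaller slope therefore has positive order at $n/h$. Then $(\dd_0+\delta_\gamma)^2-f_0$ has positive order in $C^2$, whereas $w^n$ has order zero there. So no such point exists, and
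\begin{equation}\label{eq:terminal}
\Vol(M(n/h-\varepsilon,\xi))=0.
\end{equation}
By wall-crossing and induction on $\lambda$, every $\Vol(N)$ is finite.

Suppose that $\Gamma_\mu$ has been chosen for $\mu<\lambda$, so that $\Vol-\sum_{\mu<\lambda}\Gamma_\mu\Vol_\mu$ vanishes on types less than $\lambda$. On type $\lambda$ this difference has no jumps, so it is a constant, which we call $\Gamma_\lambda$. Since $\Vol_\lambda$ equals $1$ on type $\lambda$ and vanishes on types that do not dominate $\lambda$, this proves the expansion and its uniqueness. The vanishing at $\nu=n/h$ follows from \eqref{eq:terminal} and Proposition~\ref{prop:wall}(a) for $\Vol_\mu$.

Finally, call a lift of an object of type $\lambda$ \emph{exceptional} if $\rk O\neq|\lambda|^2$. By Lemma~\ref{lem:volume} and \eqref{eq:drop}, a point $\gamma\in H^1_{\geq0}$ is an exceptional lift of $M_{\bar\gamma}$ exactly when $\dim B_\gamma\neq|\lambda|^2$, where $\lambda$ is the type of $M$. This condition does not involve $p$. So the total density of the exceptional lifts also satisfies Proposition~\ref{prop:wall}. It vanishes for $M=0$ and in the situation of \eqref{eq:terminal}. By induction it vanishes everywhere, and there are no exceptional lifts.\qed

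\section{Characters at a root of unity and proof of Theorem~\ref{thm:germs}}
\subsection{Reduction to rank one}
This subsection adapts the methods of \cite{FM,Nak04}. We use formal monomials $A^v=\prod A_{i,s}^{v_i(s)}$ for $v\geq0$ in $\mathcal L$. For $m\in\mathcal L$, define a linear map by
\[ \langle A^v\rangle_m=t^{\kappa(m,v)-\nu(|\lambda(m)|^2-|g|^2)/2}\,e^g,\qquad g=\lambda(m-Cv). \]
By \eqref{eq:add}, $\langle A^vG\rangle_m$ is a power of $t$ times $\langle G\rangle_{m-Cv}$. For a configuration $M$ with multiplicity function $m$, put
\[ G_M=\sum_{U\subseteq\PP_M}A^{\dim\PP_M/U},\qquad\Psi_M=\langle G_M\rangle_m. \]
If $M$ is generic, its graded submodules split, so $G_M$ is the product of the polynomials $G_{i,s}:=G_{M_i(s)}$ of its summands.

For $j\in I$ and $m_j\geq0$, put $E_j(m)=\prod_s\sum_k\qb{m_j(s)}{k}A_{j,s}^k$. Let $\cK_j(m)$ be the span of the $A^vE_j(m-Cv)$ with $(m-Cv)_j\geq0$, and let $\cK(m)=\bigcap_j\cK_j(m)$.

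Given $m$ and $m'$, define $A^v*A^{v'}=q^dA^{v+v'}$, where
\[ d=\sum_{i,s}\bigl(v_i(s)(m'-Cv')_i(s+\nu)+v'_i(s)m_i(s)\bigr). \]
This $d$ is the amount by which $\kappa(m+m',v+v')$ drops when $m'$ and $v'$ are translated by a small $\varepsilon>0$.

\begin{lemma}\label{lem:rankone}~
\begin{enumerate}
\item $G_M\in\cK(m)$.
\item If $G\in\cK(m)$, then $\langle G\rangle_m$ is $W$-invariant.
\item $\cK(m)*\cK(m')\subseteq\cK(m+m')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Group the submodules according to their components away from $j$. Each group has a largest member $U$, and $\PP_M/U$ has no socle at $j$. The members of the group correspond to the graded quotients of $(\operatorname{top}U)_j$. By \eqref{eq:topsoc}, the group contributes $A^vE_j(m-Cv)$.

(b) It suffices to show that $\langle E_j(m)\rangle_m$ is fixed by the $j$-th simple reflection. List the support of $m_j$ with multiplicity as $s_1,\dots,s_k$. Increase $\nu$ slightly to an irrational number, and separate equal points by a much smaller amount. Apart from an invariant Gaussian factor, the coefficient of $e^{\lambda(m)-l\alpha_j}$ is then
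\[ c_{k,l}=\sum_{J\subseteq\{1,\dots,k\},\ |J|=l}t^{\sum_{a\in J,\,b\notin J}N_{ab}},\qquad N_{ab}=\#\bigl((s_b+\Z)\cap[s_a,s_a+\nu]\bigr). \]
We show that $c_{k,l}=c_{k,k-l}$ by induction on $k$. For equally spaced points, $\sum_bN_{ab}=\sum_bN_{ba}$ for every $a$, so replacing $J$ by its complement preserves the exponent. Now move the points along a generic path. When two points pass each other, the sum is only relabelled. When $s_b$ passes $s_a+\nu$, only the terms with $a\in J$ and $b\notin J$ change. In these terms, any other index $i$ contributes $N_{ai}=N_{ib}$ whether or not it lies in $J$. So the change is $c_{k-2,l-1}$ times a factor independent of $l$, and the symmetry persists.

(c) By \eqref{eq:add} it suffices to treat $E_j(m)*E_j(m')$. Take graded vector spaces $K,K'$ of dimensions $m_j,m'_j$. Count the pairs consisting of a map $\beta=(K_s\to K'_{s+\nu})_s$ and a graded subspace $\tl U$ with $\im\beta\subseteq\tl U\subseteq\ker\beta\oplus K'$. Prescribe the projection of $\tl U$ to $K$ and the intersection $\tl U\cap K'$, of codimensions $v$ and $v'$. The number of pairs is then $q^d$, since here
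\[ d=\sum_s\bigl(v(s)(m'_j-v')(s+\nu)+v'(s)(m_j-v)(s)\bigr). \]
Fixing $\beta$ first instead gives $E_j(m)*E_j(m')=\sum_\beta A^{\rk\beta}E_j(m+m'-C\rk\beta)$.
\end{proof}

Suppose that $\nu$ is irrational or equals $n/h$. Then $G_{i,s}$ counts the submodules of $\Pi_{\omega_i}$ that are graded by path length. Its coefficients are polynomials in $q$ that do not depend on the field. To see this, take $\nu$ irrational and $v\neq0$, and choose a vertex $j$ where $v$ reaches its greatest path length. Then $(m-Cv)_j$ takes a negative value, so Lemma~\ref{lem:rankone}(a) expresses the coefficient of $A^v$ as a universal $\Z[q]$-combination of earlier coefficients.

Let $M_\lambda$ be the configuration of type $\lambda$ at $\nu=0$ and $\xi=0$. By Proposition~\ref{prop:wall}(a), $\Vol_\mu(M_\lambda)$ can be computed at a nearby generic parameter, so it is a universal Laurent polynomial in $q$. By Theorem~\ref{thm:nilpotent}, it is also $t^{(|\lambda|^2-|\mu|^2)/2}$ times a number of submodules of $\Pi_\lambda$. A polynomial point count equals the virtual Poincar\'e polynomial \cite{Katz}, so \eqref{eq:betti} gives
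\begin{equation}\label{eq:whittaker}
\Vol_\mu(M_\lambda)=[e^\mu]p_\lambda.
\end{equation}

From now on $\nu=n/h$. Define a functional on $W$-invariants by
\[ \ell\Bigl(\sum_gc_ge^g\Bigr)=\sum_{\mu\text{ dominant}}\Gamma_\mu\,t^{-\nu|\mu|^2/2}c_\mu. \]
Theorems~\ref{thm:nilpotent} and \ref{thm:expansion} say that
\begin{equation}\label{eq:kill}
\ell(1)=1,\qquad\ell(\Psi_M)=0\quad\text{for every generic }M\neq0.
\end{equation}
Taking one $M$ of each type gives a unitriangular system. So $\Gamma_\mu$ is a universal element of $\Z[t^{\pm1}]$, and it is zero unless $\mu\in Q$. The equations \eqref{eq:kill} hold for infinitely many $q$, hence identically. For the rest of this section $t$ is an indeterminate, and we work over $\K=\C(t^{1/N})$ for a sufficiently divisible $N$.

\subsection{Central elements}
Let $\psi$ be the $\K$-algebra endomorphism $e^g\mapsto e^{hg}$.

\begin{proposition}\label{prop:central}
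For $\chi\in\C[P]^W$ and $\Psi\in\K[P]^W$, we have $\ell(\psi(\chi)\Psi)=\ell(\psi(\chi))\,\ell(\Psi)$. The value $\ell(\psi(\chi))$ does not depend on $n$.
\end{proposition}
\begin{proof}
Choose a bipartition $o:I\to\{0,1\}$ and put $\Sigma_i=o_i\nu/2+\nu\Z\subset\R/\Z$, a set of $h$ elements. For $\omega\in P$, let $\underline\omega\in\mathcal L$ equal $(\omega,\alpha_i)$ on $\{i\}\times\Sigma_i$ and zero elsewhere. For $\beta=\sum\beta_i\alpha_i$, let $v(\beta)$ equal $\beta_i$ on $\{i\}\times\Sigma_i$ and zero elsewhere. Then $Cv(\beta)=\underline\beta$. For an irreducible character $\ch_\lambda=\sum_\omega k_\omega e^\omega$ of $\g$, put
\[ Z_\lambda=\sum_\omega k_\omega\,q^{h(|\lambda|^2-|\omega|^2)/2}A^{v(\lambda-\omega)}. \]

\smallskip\noindent\emph{Step 1. $Z_\lambda\in\cK(\underline\lambda)$.}

Decompose $\ch_\lambda$ into $\alpha_j$-strings. It suffices to show that $\sum_{i=0}^kq^{hi(k-i)}A^{iv(\alpha_j)}\in\cK_j(\underline\omega)$ when $(\omega,\alpha_j)=k\geq0$. Number $\Sigma_j$ by $s\in\Z/h$, in steps of $\nu$. For $l=(l_s)\geq0$ with $l_s+l_{s-1}\leq k$, consider the sum
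\[ \sum_l\Bigl(\prod_s(-1)^{l_s}q^{\binom{l_s}2}\qb{k-l_{s-1}}{l_s}\Bigr)A^lE_j(\underline\omega-Cl). \]
Since $\qb{k-l_{s-1}}{l_s}\qb{k-l_{s-1}-l_s}{v_s-l_s}=\qb{k-l_{s-1}}{v_s}\qb{v_s}{l_s}$, its coefficient of $A^v$ is
\[ \prod_{s\in\Z/h}\ \sum_{l\geq0}(-1)^lq^{\binom l2}\qb{v_s}{l}\qb{k-l}{v_{s+1}}. \]
By M\"obius inversion, the inner sum counts the subspaces of $\k^k$ of codimension $v_{s+1}$ that meet a fixed $v_s$-dimensional subspace trivially. It is zero if $v_{s+1}<v_s$, and it is $q^{i(k-i)}$ if $v_{s+1}=v_s=i$. Going around the cycle, only constant $v$ survive, with the required coefficients.

\smallskip\noindent\emph{Step 2. Expansion in products.}

For each $m\geq0$ supported on the sets $\Sigma_i$, list its elements in some order, and let $G^*_m$ be the $*$-product of the corresponding $G_{i,s}$. It lies in $\cK(m)$ and has constant term $1$. If $A^v$ is a minimal monomial of an element of $\cK(\underline\lambda)$, then $\underline\lambda-Cv\geq0$. Only finitely many $v$ supported on the $\Sigma_i$ have this property. Successive subtraction therefore gives
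\begin{equation}\label{eq:Z}
Z_\lambda=\sum_vc_v(q)\,A^vG^*_{\underline\lambda-Cv}.
\end{equation}
Identify $\Sigma_i$ with $(o_i+2\Z)/2h\Z$ by $k\mapsto k\nu/2$. In these coordinates $C$, $G_{i,s}$, $*$ and $Z_\lambda$ do not involve $n$. So the $c_v(q)$ can be taken independent of $n$.

\smallskip\noindent\emph{Step 3. Evaluation.}

Let $M$ be generic, with multiplicity function $m$ and no $\xi_k$ in $\Z+\frac\nu2\Z$. A closed interval of length $\nu$ contains $n$ points above $\Sigma_i$, or $n+1$ if its endpoints lie above $\Sigma_i$. So for $A^v$ in $G_M$ and $g=\lambda(m-Cv)$,
\[ \kappa(\underline\lambda+m,\,v(\lambda-\omega)+v)=\kappa(m,v)+h(n+1)\frac{|\lambda|^2-|\omega|^2}2+n\bigl((\lambda,\lambda(m))-(\omega,g)\bigr). \]
Substituting this in the definition gives
\[ \langle Z_\lambda G_M\rangle_{\underline\lambda+m}=\psi(\ch_\lambda)\,\Psi_M. \]

On the other hand, by the meaning of $*$, we have $\langle G^*_{m'}G_M\rangle_{m'+m}=\Psi_{M'\oplus M}$ for a generic perturbation $M'$ of $m'$. So \eqref{eq:Z} and \eqref{eq:kill} give $\ell(\psi(\ch_\lambda)\Psi_M)=0$ for $M\neq0$. These $\Psi_M$ span $\ker\ell$, which proves the first assertion.

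For $M=0$, only the terms with $Cv=\underline\lambda$ survive. They have $\kappa(\underline\lambda,v)=\frac12[v,\underline\lambda]=(n+1)h|\lambda|^2/2$. Hence $\ell(\psi(\ch_\lambda))=t^{h|\lambda|^2/2}\sum_{Cv=\underline\lambda}c_v(q)$, which does not depend on $n$.
\end{proof}

\subsection{The support of $\ell$}
For $u\in P/hQ$, let $\tau_u$ be the point $e^g\mapsto\zeta^{(u,g)}t^{-(\rho,g)/h}$ of the torus $\operatorname{Spec}\K[P]$. No two of these points are $W$-conjugate.

\begin{proposition}\label{prop:support}
The functional $\ell$ is a $\K$-linear combination of the evaluations at $\tau_{\sigma\rho}$ for $\sigma\in W$.
\end{proposition}
\begin{proof}
First let $n=1$, and write $\ell_1$ for $\ell$. No nonzero $M_\lambda$ has a lift, because $f_0+w$ is smooth. By Theorem~\ref{thm:expansion} and \eqref{eq:whittaker}, $\Gamma$ kills every $p_\lambda$ with $\lambda\neq0$. So it is the constant term against \eqref{eq:mac}, which means that
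\[ \ell_1\Bigl(\sum c_ge^g\Bigr)=\sum_g\sgn(\rho-g)\,t^{-(\rho,g)/h}c_g. \]
This is a combination of evaluations at the $\tau_{\sigma\rho}$, with coefficients adding up to $1$. We draw two conclusions.

First, $\ell_1(\psi(\chi))=\chi(\tau_\rho^h)$, and by Proposition~\ref{prop:central} the same holds for every $n$. So $\ell$ vanishes on the ideal generated by the $\psi(\chi)-\chi(\tau_\rho^h)$. The point $\tau_\rho^h$ has trivial stabilizer in $W$, so this is the reduced ideal of its $h$-th roots. Thus
\[ \ell(\Psi)=\sum_{u\in(\rho+Q)/hQ}c_u\Psi(\tau_u),\qquad c_u\in\K. \]

Second, let $\chi_i$ be the specialization of $\Psi_{M_i(\xi)}$ at $t^{1/N}=1$. It does not depend on $n$ or $\xi$. The $\chi_i$ freely generate $\C[P]^W$, since $\chi_i$ has leading term $e^{\omega_i}$. Specializing $\ell_1(\Psi_{M_i(\xi)})=0$ shows that their common zeros are exactly the points $e^g\mapsto\zeta^{(\sigma\rho,g)}$. Let $\mathfrak m\subset\C[P]^W$ be the ideal they generate.

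Now put $t=\exp\hbar$ and write $\ell=\sum_{j\geq0}\hbar^j\ell^{(j)}$. For generic $M$ with $L$ summands, $\Psi_M$ is a sum over $L$-tuples of monomials. The exponent of $t$ is a sum of terms that each depend on at most two entries of the tuple. So the $\hbar^j$-coefficient of $\Psi_M$ lies in $\mathfrak m^{L-2j}\C[P]$, and hence in $\mathfrak m^{L-2j}$ by averaging over $W$. The constant coefficient is $\prod_k\chi_{i_k}$. From \eqref{eq:kill} and induction on $j$ we obtain $\ell^{(j)}(\mathfrak m^{2j+1})=0$.

Suppose $u\notin W\rho+hQ$. Then some $\chi_i(\tau_u)$ is a unit in $\C[\![\hbar]\!]$. Choose an invariant $\Psi$ that equals $1$ at $\tau_u$ and $0$ at the other $\tau_{u'}$. Then $c_u\chi_i(\tau_u)^L=\ell(\Psi\chi_i^L)$ tends to zero $\hbar$-adically as $L\to\infty$. So $c_u=0$.
\end{proof}

\subsection{The coefficients}
\begin{lemma}\label{lem:weil}
Let $\varphi:P/hQ\to\C$ be a linear combination of the characters $\zeta^{(\sigma\rho,\cdot)}$. If $\zeta^{|u|^2/2}$ is constant on the support of $\varphi$, then $\varphi$ is a multiple of $\sgn$.
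\end{lemma}
\begin{proof}
We use the Weil representation. Let $\mathsf T$ be multiplication by $\zeta^{|u|^2/2}$, and let $\mathsf S$ be the Fourier transform with kernel $\zeta^{-(u,u')}$. Completing the square shows that $\mathsf{TSTST}$ is a nonzero multiple of $\mathsf S$. Also $\mathsf S^2$ commutes with $\mathsf T$. The function $\mathsf S\varphi$ is supported on $W\rho$, so both $\varphi$ and $\mathsf S\varphi$ are eigenvectors of $\mathsf T$. Hence $\mathsf S\varphi$ is proportional to $\mathsf S^2\varphi$. So $\varphi$ is proportional to $\mathsf S\varphi$ and is supported on $W\rho$.

Both $\varphi$ and $\sgn$ are eigenfunctions of $\varphi\mapsto\sum_\alpha\varphi(\cdot+\alpha)$, summed over all roots, with the same eigenvalue. Comparing norms, $\rho+\alpha\in W\rho+hQ$ forces $(\rho,\alpha)\equiv-1\pmod h$. So $\alpha$ is the highest root or the negative of a simple root, and then $\rho+\alpha\equiv s_\alpha\rho$. The eigenvalue is therefore $-(r+1)$. It follows that the value of $\varphi/\sgn$ at $\sigma\rho$ is the average of its values at the $r+1$ points $\sigma s_\alpha\rho$. By the maximum principle it is constant.
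\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:germs}]
By Proposition~\ref{prop:support},
\[ \Gamma_\mu=\sum_{g\in W\mu}\varphi(g)\,t^{\Delta(g)}, \]
where $\varphi$ is a $\K$-linear combination of the $\zeta^{(\sigma\rho,\cdot)}$. The evaluations at the $\tau_u$ are linearly independent, so no other function $P/hQ\to\K$ satisfies these equations. Since $\Gamma_\mu=0$ off $Q$, the function $\varphi$ is supported on $Q$.

On $Q$, the class of $\Delta(g)$ modulo $\Z$ is $hQ$-periodic. Apply $\operatorname{Gal}(\K/\C(t))$, which fixes every $\Gamma_\mu$. Uniqueness gives $\varphi(g)\in t^{-\Delta(g)}\C(t)$. Expand $\varphi=\sum_kt^{k/h}\varphi_k$ as a Laurent series. Each $\varphi_k$ is a complex linear combination of the $\zeta^{(\sigma\rho,\cdot)}$, supported on $\{g\in Q:h\Delta(g)\equiv-k\pmod h\}$.

Choose $n'$ with $nn'\equiv1\pmod h$. For $g\in Q$,
\[ \tfrac12|g-n'\rho|^2-\tfrac12|n'\rho|^2\equiv n'h\Delta(g)\pmod h. \]
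So Lemma~\ref{lem:weil} applies to $u\mapsto\varphi_k(u+n'\rho)$, and $\varphi(g)$ is a constant multiple of $\sgn(g-n'\rho)$. By \eqref{eq:anti}, so is $\sgn(\rho-ng)$, because $\rho-ng=-n(g-n'\rho)+(1-nn')\rho$. Both functions equal $1$ at $g=0$, so they agree.
\end{proof}

\section{From germs to masses and proof of Theorems~\ref{thm:main} and \ref{thm:refined}}
\begin{lemma}\label{lem:herbrand}
Every matrix factorization $M$ of $f_0+w^n$ over $\k[\![x,y,z,w]\!]$ satisfies $\dim H^0(M,M)=\dim H^1(M,M)<\infty$.
\end{lemma}
\begin{proof}
The cohomology is killed by $f_0+w^n$ and by the partial derivatives of $f_0$, so it is finite-dimensional. Extend scalars to $\bar\k$. The function $\chi(N)=\dim H^0(M,N)-\dim H^1(M,N)$ is additive on maximal Cohen--Macaulay modules and vanishes on free ones. The module $R\otimes_{\k[\![x,y,z]\!]}M$ is free. It is filtered by the twists of $M$ under $w\mapsto\upsilon w$, where $\upsilon$ runs over the roots of $\upsilon^n=1$ with multiplicity.

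Let $\mathbb G_m$ act on $R$ with weights $(n\deg x,n\deg y,n\deg z,h)$; in type $A$, use $\deg x=1$ and $\deg y=h-1$ here. Since $\gcd(n,h)=1$, each of the twists above comes from this action. In the family of all twists, the Hom complex is flat over $\mathbb G_m$ and has finitely generated cohomology, so $\chi$ is constant. Hence $n\chi(M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refined}]
At $\nu=0$, the ring of elements of order $\geq0$ is $S[\![w]\!]$. Completing further to $\k[\![x,y,z,w]\!]$ is a quasi-isomorphism on Hom complexes, because it is one modulo $w$. The first step in the proof of Lemma~\ref{lem:model} shows that every factorization over the completion arises in this way. So the objects counted by $\mass_\lambda(R)$ are the orbits of $\Aut M_\lambda$ on the classes of lifts of $M_\lambda$.

For a lift $\tl N$, the image of $\End\tl N$ in $\End M_\lambda$ has codimension $\|O\|=\rk O=|\lambda|^2$, by Theorem~\ref{thm:expansion}. The units of this image form the stabilizer of $\tl N$. An endomorphism of $\tl N$ is invertible exactly when its reduction is. Also $\tor(\tl N)=\dim\Ext^1(\tl N,\tl N)=\dim\End\tl N$, by Lemma~\ref{lem:herbrand}. The orbit-stabilizer formula now gives
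\[ \mass_\lambda(R)=\frac{|\End M_\lambda|}{|\Aut M_\lambda|}\sum_{\tl N}t^{|\lambda|^2+\tor(\tl N)/2}=\frac{t^{|\lambda|^2/2}}{\prod_i(t;t)_{\lambda_i}}\Vol(M_\lambda). \]
Apply Theorems~\ref{thm:expansion} and \ref{thm:germs} and formula \eqref{eq:whittaker}.
\end{proof}

\subsection{The product side}\label{sub:product}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d=h+n$. Sum Theorem~\ref{thm:refined} over $\lambda$ using \eqref{eq:theta}. The double sum converges absolutely, because the $p_\lambda$ have nonnegative coefficients. We obtain
\[ \mass(R)=\frac{\Theta}{(t;t)_\infty^r},\qquad\Theta=\sum_{g\in Q}\sgn(\rho-dg)\,t^{(|\rho-dg|^2-|\rho|^2)/2hd}. \]
Since $\rho/d$ lies in the interior of the fundamental alcove, $|\rho-dg|>|\rho|$ for $g\neq0$. So $\Theta$ is a series in $t$ with lowest term $1$.

Choose integers $h',d'$ with $hh'+dd'=1$, and put $u=d'\rho-g$. Then $\rho-dg=du+hh'\rho$. By \eqref{eq:anti}, $\sgn(du+hh'\rho)=\pm\sgn(u)$ with a fixed sign. Hence
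\begin{equation}\label{eq:FKW}
\Theta=\pm\,t^{-|\rho|^2/2hd}\sum_{u\in P}\sgn(u)\,t^{|du+hh'\rho|^2/2hd}.
\end{equation}
Up to a signed power of $t$, this is \eqref{eq:mac} with $t$ replaced by $t^d$ and $e^\beta$ by $t^{h'(\rho,\beta)}$. For a root $\alpha$, let $k_\alpha\in\{1,\dots,d-1\}$ be the residue of $h'(\rho,\alpha)$ modulo $d$. Quasi-periodicity of the theta factors and comparison of lowest terms give
\[ \Theta=(t^d;t^d)_\infty^r\prod_\alpha(t^{k_\alpha};t^d)_\infty, \]
where $\alpha$ runs over all roots.

If $d\mid i$, the exponent of $(1-t^i)^{-1}$ in $\mass(R)$ is therefore $0=\mathsf r(i)$. Otherwise let $k\in\{1,\dots,d-1\}$ be the residue of $hi$. The number of roots of height $k$ is $\#\{j:m_j\geq k\}$, and the exponents are symmetric under $m\mapsto h-m$. So the exponent of $(1-t^i)^{-1}$ is
\[ r-\#\{j:m_j\geq k\}-\#\{j:m_j\geq d-k\}=\#\{j:k-n<m_j<k\}=\mathsf r(i).\qedhere \]
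\end{proof}

The irreducible characters of $\mathcal W_\g(h,d)$ are, up to a common power of $t$, the series
\[ \pm(t;t)_\infty^{-r}\sum_u\sgn(u)\,t^{|du-h\Lambda|^2/2hd} \]
with $\Lambda\in P$ regular modulo $d$; see \cite{FKW,Ara}. Formula \eqref{eq:FKW} is the case $\Lambda=-h'\rho$. Its lowest term comes from the shortest regular weight $\rho$, so this module has the least conformal weight.

\subsection{Torus knot singularities}
\begin{proof}[Proof of Proposition~\ref{prop:typeA}]
Let $R_1=\k[\![T^a,T^b]\!]$, $\mathcal O=\k[\![T]\!]$ and $\delta=\dim\mathcal O/R_1$. By Kn\"orrer periodicity \cite{Kno}, we may compute \eqref{eq:mass} in the stable category of torsion-free $R_1$-modules. Let $\mathcal E_N$ be the set of $R_1$-submodules of $\mathcal O^N$ that generate it over $\mathcal O$. By \cite[\S3]{HJO}, $t^{N^2\delta}|\mathcal E_N|=N_{a,b;N}(t,1)$, which tends to $N_{a,b;\infty}(t,1)$.

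The $\mathrm{GL}_N(\mathcal O)$-orbits on $\mathcal E_N$ are the isomorphism classes of torsion-free modules $L$ of rank $N$. The endomorphisms of $L$ that factor through a free module form a lattice whose $R_1$-dual under the matrix trace form is $\End_{R_1}L$. The lattice $\End_{R_1}(R_1^N)$ is self-dual, and $R_1$ is Gorenstein. So $\End_{R_1}L$ has index $q^{N^2\delta}|\underline{\End}\,L|^{-1/2}$ in $\End_{\mathcal O}(\mathcal O^N)$. Write $L=R_1^{N-k}\oplus L_0$, where $L_0$ has rank $k$ and no free summand. Passing to unit groups gives
\[ t^{N^2\delta}|\mathcal E_N|=\sum_{[L_0]:\ k\leq N}\frac{(t;t)_N}{(t;t)_{N-k}}\cdot\frac{|\underline{\End}\,L_0|^{1/2}}{|\underline{\Aut}\,L_0|}. \]
Let $N\to\infty$, and use monotone convergence and Lemma~\ref{lem:herbrand}.
\end{proof}

\section{Further discussions and future directions}
In type $A$, \cite{HJO} writes the mass as an explicit multisum over a gap poset. In types $D$ and $E$, Proposition~\ref{prop:wall} and \eqref{eq:terminal} compute each $\mass_\lambda(R)$ by a finite recursion with nonnegative terms, but we have not turned this into a closed multisum. Such a formula would give identities of Andrews--Gordon type in these types for every $n$ prime to $h$.

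When $\gcd(n,h)>1$, lifts can survive up to the slope $n/h$, and \eqref{eq:terminal} must be replaced by a count of graded factorizations. We do not determine the mass in that case, or for a general isolated compound Du Val singularity. The cabling formula of \cite{Obl} suggests looking for a product over the successive slopes of the singularity.

Finally, \eqref{eq:mass} makes sense for every isolated hypersurface singularity of odd dimension. It would be interesting to know for which threefolds it converges, and in particular whether it does for every canonical singularity.

\end{document}
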